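\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, total={5.7in, 8.8in}, hmarginratio=1:1]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\renewcommand{\L}{\mathcal{L}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Jordan curves on arbitrary surfaces]{Curve shortening flow from Jordan curves\\ on arbitrary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Jordan curve $\gamma$ on every Riemannian surface is the initial value of a smooth curve shortening flow, and we determine all such flows. If $\gamma$ is two-sided they are in bijection with the measurable functions $f:\gamma\to[0,1]$, taken up to sets of area zero. In all cases the flow is unique exactly when $\gamma$ has area zero. We also show that the level-set flow of an arbitrary compact connected set in a closed surface is instantly smooth. These results extend theorems of Lauer for the plane and the round sphere.

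The proofs rest on a length estimate that depends on the area between two curves, and on a cancellation estimate for the linearized flow.
\end{abstract}

\maketitle

\section{Introduction}

Curve shortening flow is smoothing. One would like to know how rough its initial data may be, and how much of the solution rough data determine. Lauer showed that any Jordan curve in the plane~\cite{L1} or in the round sphere~\cite{L2} can be evolved. A curve of area zero has a unique evolution, and a curve of positive area fattens under the level-set flow. Here we remove all assumptions on the surface and find all the solutions.

We say that a smooth solution $\gamma_t$, $0<t<T$, \emph{emanates} from a Jordan curve $\gamma$ if, after reparametrization by homeomorphisms of $\sphere^1$, it converges uniformly to $\gamma$ as $t\to0^+$. Solutions that differ by reparametrization are identified. When $\gamma$ is two-sided we fix an annular neighbourhood of $\gamma$ and one of its ends. We write $\Omega$, or $\Omega_t$, for the open part of the annulus between that end and $\gamma$, or $\gamma_t$. Area is denoted by $|\cdot|$, and $\rightharpoonup$ denotes weak-$*$ convergence in $L^\infty$. Our main result is the following.

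\begin{thm}\label{main}
Let $\Sigma$ be a smooth Riemannian surface without boundary, not necessarily complete or orientable, and let $\gamma:\sphere^1\to\Sigma$ be a Jordan curve. Then there is a maximal smooth solution of curve shortening flow emanating from $\gamma$. Moreover:
\begin{enumerate}
\item Every smooth immersed solution emanating from $\gamma$ is embedded.
\item The maximal solution is unique if and only if $|\gamma|=0$.
\item If $\gamma$ is two-sided, then each solution has a \emph{density}: a measurable function $f:\gamma\to[0,1]$, extended by zero, such that
$$
\one_{\Omega_t}\rightharpoonup \one_\Omega+f\qquad\text{as }t\to0^+.
$$
Every such $f$, taken up to sets of area zero, is the density of exactly one maximal solution.
\item This solution depends continuously on $(\gamma,f)$. If $\gamma^n\to\gamma$ uniformly and $\one_{\Omega^n}+f^n\rightharpoonup\one_\Omega+f$, then the corresponding solutions converge smoothly on compact subintervals of the interval of existence of the limit.
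\end{enumerate}
\end{thm}

Thus the only information missing from a curve of positive area is how its own area is shared between its two sides. The classification in (3) appears to be new even in the plane. Its analogue for one-sided curves is given in Section~\ref{proof_sec}. On the sphere it extends the criterion for long-time existence in~\cite{L2} to all solutions from all Jordan curves.

\begin{cor}\label{spherecor}
Let $\Omega$ be a complementary component of a Jordan curve $\gamma$ in the unit sphere, and put $A_f=|\Omega|+\int_\gamma f$. The solution with density $f$ has maximal time
$$
T=\log\frac{2\pi}{|2\pi-A_f|}\in(0,\infty].
$$
In particular, some solution exists for all time if and only if neither complementary component has area greater than $2\pi$.
\end{cor}

Our second result concerns the level-set flow. Its smoothness was proved in~\cite{L1} for compact connected planar sets that are locally connected, and by Lam and Lauer~\cite{LL} for the topologist's sine curve. We show that local connectedness is never needed.

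\begin{thm}\label{continuum}
Let $X$ be a compact connected subset of the plane or of a closed Riemannian surface. For every $t>0$ the level-set flow $X_t$ is empty, a point, a smooth embedded closed curve, or a compact connected subsurface with smooth (possibly empty) boundary.
\end{thm}

Recall that a smooth family of immersions $\gamma_t:\sphere^1\to\Sigma$ moves by curve shortening flow if
$$
\frac{\partial\gamma}{\partial t}=\kappa\nu,
$$
where $\nu$ is a unit normal and $\kappa$ the corresponding geodesic curvature. The theory for smooth data is due to Gage and Hamilton~\cite{GH}, Grayson~\cite{Gr} and Angenent~\cite{An90,An91}. Ecker and Huisken~\cite{EH} treated uniformly locally Lipschitz data, and Hershkovits~\cite{He} treated Reifenberg sets in Euclidean space. Ma~\cite{Ma} studied continuous dependence on the initial Jordan curve in the plane and asked for an extension to other surfaces. Part (4) of Theorem~\ref{main} provides one.

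The arguments of~\cite{L1,L2} use special barriers, namely grim reapers and their substitutes on $\sphere^2$. We replace these by the following estimate, in which $\L$ is length and $K$ is Gauss curvature.

\begin{thm}\label{length}
Let $\Sigma$ be complete and orientable, with $|K|\le\Lambda$ and positive injectivity radius. Let $\alpha_t$, $0\le t\le T$, be a smooth embedded solution, and suppose that $a>0$ and $0<t_0<T$ satisfy
\begin{equation}\label{threshold}
\pi t_0>a\left(1+2\Lambda t_0e^{\Lambda t_0}\right).
\end{equation}
Then there is a constant $C=C(\Sigma,\alpha,T,a,t_0)$ such that
$$
\L(\beta_{t_0})\le C
$$
for every smooth embedded solution $\beta_t$, $0\le t\le T$, for which $\alpha_0$ and $\beta_0$ bound an annulus of area at most $a$.
\end{thm}

In the plane \eqref{threshold} reads $t_0>a/\pi$. Sobnack and Topping~\cite{ST1} proposed the principle that one curve controls the regularity of another from exactly this time onward. They proved it for graphs over a line and showed that no estimate holds earlier in that setting; see also~\cite{ST2}. Theorem~\ref{length} is a form of their principle for closed curves, with a constant that depends on the whole solution $\alpha_t$.

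\subsection{Outline of the proofs}

For Theorem~\ref{length} we study the subsets of the evolving annulus that have large area and small relative perimeter. The differential inequality that we use goes back to Hamilton~\cite{Ha} and Andrews and Bryan~\cite{AB}, who propagated isoperimetric bounds satisfied by smooth initial curves. We use it to create such a bound where there was none. Theorem~\ref{continuum} follows by applying the estimate to the boundaries of shrinking neighbourhoods of $X$.

Theorem~\ref{length} also implies a straightening lemma on any surface. With it, Lauer's method of evolving foliations~\cite{L1} gives compactness for the flows of arbitrary smooth approximations of a Jordan curve.

To identify the limit we connect two approximations by a path of curves. The area swept out by a path grows at most exponentially under the flow; in the plane this is the contraction property of Zhang, Olson, Khan and Angenent~\cite{ZOKA}. When $|\gamma|>0$ the swept area need not be small at $t=0$. However, if the approximations have the same limiting density, the path can be chosen so that it removes area and deposits it nearby at the same rate. We show that the two contributions cancel almost immediately.

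\tableofcontents

\section{Standard facts and compactness}

Unless stated otherwise, $\Sigma$ is as in Theorem~\ref{length}. We write $\beta_t$ for the evolution of a smooth closed curve $\beta$. We use the following facts from~\cite{GH,Gr,An88,An90,An91}.

\begin{itemize}
\item[(F1)] A smooth closed curve has a unique evolution, which depends smoothly on the curve. Embedded curves stay embedded and disjoint curves stay disjoint. On a closed surface an embedded solution either exists for all time or shrinks to a point.
\item[(F2)] If two embedded solutions initially meet in finitely many points, the number of these points does not increase, and the curves are transverse except at finitely many times.
\end{itemize}
If the boundary of a compact region $D_t$ moves by the flow, then by Gauss--Bonnet
\begin{equation}\label{area}
\frac{d}{dt}|D_t|=-2\pi\chi(D_t)+\int_{D_t}K.
\end{equation}
Let $s$ be arclength along a solution, $e$ the unit tangent, and $\Box=\partial_t-\partial_s^2$. The restriction of an ambient function $W$ satisfies
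\begin{equation}\label{box}
\Box W=W_t-\nabla^2W(e,e).
\end{equation}
Fix $r_0>0$, less than the injectivity radius, so that the distance $r$ from any point satisfies $\nabla^2r^2(e,e)\ge1$ for unit vectors $e$ on $\{r\le r_0\}$. Then $\Box(r^2+t)\le0$ there. Hence \emph{a solution contained in a ball of radius $\delta\le r_0$ ceases to exist within time $\delta^2$}.

\begin{lem}\label{compact}
Let $\Sigma$ be closed and orientable. Let $\beta^n_t$ be embedded solutions on $[0,T_n)$, with $T_n\to T\in(0,\infty]$. Suppose that $\limsup_n\L(\beta^n_t)<\infty$ for every $t\in(0,T)$. Then a subsequence converges to an embedded solution, smoothly and with multiplicity one, on compact subintervals of $(0,T)$.
\end{lem}

\begin{proof}
Short curves become extinct quickly, so the lengths are bounded below on compact subintervals of $[0,T)$. Fix $0<t_1<t_2<T$. Since $\frac{d}{dt}\L=-\int\kappa^2$, there are times $\tau_n\in[t_1,t_2]$ at which $\int\kappa^2$ is bounded independently of $n$. The inequality $\sup\kappa^2\le\L^{-1}\|\kappa\|_2^2+2\|\kappa\|_2\|\kappa_s\|_2$ gives
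$$
\frac{d}{dt}\int\kappa^2=\int(-2\kappa_s^2+\kappa^4+2K\kappa^2)\le C\Big(1+\int\kappa^2\Big)^3,
$$
so the bound persists for a definite time. During that time the curves are locally $\mathcal C^{1,1/2}$ graphs of uniform size. By interior parabolic estimates a subsequence converges smoothly to an immersed solution on an interval $(\tau,\tau')$ with $\tau\le t_2$.

Two local sheets of the limit cannot cross, so by the strong maximum principle they are disjoint or coincide. The limit therefore covers an embedded solution. The degree is one, because an embedded curve in an annulus winds around it at most once. By (F1) the convergence continues as long as the limit exists. The limit cannot shrink to a point before $T$, since the $\beta^n_t$ would then enter arbitrarily small balls. Now let $t_2\to0$ and take a diagonal subsequence.
\end{proof}

\section{Proof of the length estimate}\label{length_sec}

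All constants in this section are independent of $\beta$. If $\alpha_0$ is not contractible we lift to the annular cover that it determines. So we may assume that $\alpha_0$ separates $\Sigma$, and we treat each of its sides in turn.

Choose $a'>a$ that still satisfies \eqref{threshold}. Let $\alpha'$ be a small normal displacement of $\alpha_0$ to the side not containing $\beta_0$. We take it so close that $\alpha'_t$ exists on $[0,T]$ and that the annulus $Z_t$ between $\alpha'_t$ and $\alpha_t$ has $|Z_0|\le a'-a$. Let $M_t\supset Z_t$ be the annulus between $\alpha'_t$ and $\beta_t$. By \eqref{area},
$$
|M_t|\le A:=a'e^{\Lambda t_0}\qquad(0\le t\le t_0).
$$
We compute the curvature $\kappa$ of $\partial M_t$ with respect to the inward normal. Let $P(E)$ be the perimeter of $E\subset M_t$ in the interior of $M_t$. A set of finite perimeter is called \emph{admissible} if $|E\cap Z_t|\le\frac12|Z_t|$.

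\begin{lem}\label{discs}
There is $\delta>0$ such that the following hold for $0\le t\le t_0$.
\begin{enumerate}
\item If $E$ is admissible and $P(E)<\delta$, then $|E\cap Z_t|\le\frac14|Z_t|$.
\item Let $\Gamma\subset M_t$ be a compact, properly embedded smooth $1$-manifold of length less than $\delta$. Each component $\sigma$ of $\Gamma$ bounds a disc $D_\sigma\subset M_t$, either alone or together with an arc of $\partial M_t$. The union of these discs meets $Z_t$ in area at most $\frac14|Z_t|$.
\end{enumerate}
\end{lem}

\begin{proof}
Identify $Z_t$ with $\sphere^1\times[0,1]$, smoothly in $t$. The resulting metrics are uniformly equivalent, and (1) is the relative isoperimetric inequality.

The set of $y$ for which $\sphere^1\times\{y\}$ meets $\Gamma$ has measure at most $C\delta$. So for small $\delta$ no arc of $\Gamma$ joins the two components of $\partial M_t$. A closed component $\sigma$ bounds a disc of $\Sigma$ inside a ball of radius $\delta$. If $\delta^2<T-t_0$ this disc contains neither $\alpha'_t$ nor $\beta_t$, because both survive until time $T$. Hence it lies in $M_t$. Finally, no $D_\sigma$ contains an essential circle, so the discs are disjoint from every circle $\sphere^1\times\{y\}$ that misses $\Gamma$.
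\end{proof}

For $t$ in a subinterval of $[0,t_0]$, let $\psi(P,t)$ be a smooth function with $\psi(0,t)=0$ and $\psi_P>0$ for $P>0$. Define
$$
m(t)=\sup\{|E|-\psi(P(E),t):E\subset M_t\text{ admissible}\}\ge0,
$$
and write $D^-m(t)=\limsup_{h\to0^+}(m(t)-m(t-h))/h$.

\begin{lem}\label{ode}
Suppose that $P(E)<\delta$ whenever $E$ is admissible and $|E|>\psi(P(E),t)$. Then $m$ is continuous. If $m(t)>0$ and $t$ is not the left endpoint of the interval, the supremum is attained by a set $E$ of perimeter $P>0$, and
\begin{equation}\label{dini}
D^-m(t)\le-\pi+\frac{P^2\psi_{PP}}{\psi_P^2}-\psi_t+\Lambda\left(|E|+P\psi_P\right).
\end{equation}
\end{lem}

\begin{proof}
Choose a smooth family of diffeomorphisms $\Phi_h:M_t\to M_{t+h}$, with $\Phi_0$ the identity, that moves the boundary normally. By Lemma~\ref{discs}(1), the sets that give a positive value remain admissible under small perturbations, and in particular under $\Phi_h$. Continuity follows. A maximizer $E$ exists by compactness and lower semicontinuity for sets of finite perimeter. It has $P>0$ because it is neither null nor all of $M_t$.

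The set $E$ minimizes perimeter among all nearby sets of the same area. The regularity theory for such sets is local~\cite{Gru,Mo}; see also~\cite[\S2]{BR}. It shows that the relative boundary $\Gamma$ of $E$ consists of finitely many disjoint smooth curves of constant curvature $k$, each of which is closed or meets $\partial M_t$ orthogonally at its ends. The first variation gives $k=1/\psi_P$.

The discs $D_\sigma$ of Lemma~\ref{discs} are nested or disjoint. Let $E^*$ be their union. Its complement is connected, misses $\Gamma$, and covers three quarters of $Z_t$, so it is disjoint from $E$. Thus $E\subset E^*$. Since $E^*$ is admissible and $P(E^*)\le P(E)$, maximality forces $E=E^*$. So $E$ is a nonempty disjoint union of discs, each with either two right-angled corners or none. With $I=\overline E\cap\partial M_t$, Gauss--Bonnet gives
\begin{equation}\label{gb}
-\int_I\kappa\le-\pi+kP+\int_EK.
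\end{equation}

Next deform $E$ within $M_t$ so that $\Gamma$ initially moves with unit normal speed. Then $P'=kP$, and the second variation formula with free boundary~\cite[\S2]{BR} reads
$$
(P-k|E|)''=-\int_\Gamma(k^2+K)-\sum_{\partial\Gamma}\kappa .
$$
By maximality $0\le(\psi(P)-|E|)''=\psi_P\,(P-k|E|)''+\psi_{PP}k^2P^2$, and so
\begin{equation}\label{second}
\psi_P\sum_{\partial\Gamma}\kappa\le-kP-\psi_P\int_\Gamma K+\frac{P^2\psi_{PP}}{\psi_P^2}.
\end{equation}

Finally let $J(h)=|\Phi_hE|-\psi(P(\Phi_hE),t+h)$. Then $J(h)\le m(t+h)$ with equality at $h=0$, so $D^-m(t)\le J'(0)$. In $J'(0)$ the integrals over $\Gamma$ cancel because $k\psi_P=1$. What remains is
$$
J'(0)=-\int_I\kappa+\psi_P\sum_{\partial\Gamma}\kappa-\psi_t.
$$
Now \eqref{gb} and \eqref{second} give \eqref{dini}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{length}]
\emph{Step 1: a linear isoperimetric inequality.} Take $\psi=bP$ with $b=A/\delta$. A set with $|E|>bP$ has $P<\delta$, so Lemma~\ref{ode} applies. It gives $D^-m\le-\pi+2\Lambda A$ wherever $m>0$. Also $m(0)\le a'$. By \eqref{threshold} the time $t_1=a'/(\pi-2\Lambda A)$ lies in $(0,t_0)$, and $m=0$ on $[t_1,t_0]$. That is,
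\begin{equation}\label{linear}
|E|\le bP(E)\qquad\text{for all admissible }E\subset M_t,\quad t_1\le t\le t_0.
\end{equation}

\emph{Step 2: a sharp isoperimetric inequality.} On $(t_1,t_0]$ take
$$
\psi=\frac{P^2}{2\pi}+c(t)P^3,\qquad c(t)=\frac{B}{(t-t_1)^2},
$$
with $B$ large, so that $c\ge B/t_0^2$ is large. If $E$ is admissible and $|E|>\psi$, then \eqref{linear} gives $\psi<bP$. Hence $P<(b/c)^{1/2}<\delta$, and Lemma~\ref{ode} applies. Moreover $m(t)\le b^{3/2}c^{-1/2}$, which tends to $0$ as $t\to t_1$.

Put $z=3\pi cP$. Then $\psi_P=P(1+z)/\pi$ and $\psi_{PP}=(1+2z)/\pi$, so
$$
-\pi+\frac{P^2\psi_{PP}}{\psi_P^2}=-\frac{\pi z^2}{(1+z)^2}\le-\frac\pi4\min(1,z^2).
$$
Using $P<(b/c)^{1/2}$ we find
$$
-\psi_t=2B^{-1/2}c^{3/2}P^3\le2B^{-1/2}\min\left(b^{3/2},\,b^{1/2}c^{-1}z^2\right).
$$
Also $|E|+P\psi_P\le m+4\psi$. Here $\psi\le b^{3/2}c^{-1/2}$, and $\psi\le P^2\le c^{-2}z^2$ if $z\le1$. So for large $B$ we have $-\psi_t+4\Lambda\psi\le\frac\pi4\min(1,z^2)$, and \eqref{dini} gives $D^-m\le\Lambda m$. Hence $m\equiv0$. Writing $M=M_{t_0}$ and $c_0=c(t_0)$, we have shown that
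\begin{equation}\label{sharp}
|E|\le\frac{P(E)^2}{2\pi}+c_0P(E)^3\qquad\text{for all admissible }E\subset M.
\end{equation}

\emph{Step 3: a collar.} For $p\in\partial M$ and $r\to0$ the set $E=B_r(p)\cap M$ satisfies
$$
|E|=\tfrac\pi2r^2-\tfrac13\kappa(p)r^3+O(r^4),\qquad P(E)=\pi r-\kappa(p)r^2+O(r^3).
$$
So \eqref{sharp} implies $\kappa\le\kappa_0:=\frac32\pi^3c_0$ on $\partial M$. By comparison there is $\rho_0\in(0,\delta/2)$ such that the inward normal exponential map of $\partial M$ has Jacobian at least $\frac12$ up to distance $\rho_0$.

Let $\rho$ be the largest number such that this map embeds $\partial M\times[0,\rho)$ in $M$, and suppose that $\rho<\rho_0$. There are no focal points at distance $\rho$. So, as in Klingenberg's lemma, two normal segments of length $\rho$ join to form a smooth geodesic $\sigma$. By Lemma~\ref{discs} it cuts off an admissible disc $D$, and $|D|\le C\rho^2$ by \eqref{sharp}. Let $I=D\cap\partial M$. If $\Lambda C\rho^2\le\pi/2$ then
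$$
\kappa_0\L(I)\ge\int_I\kappa=\pi-\int_DK\ge\frac\pi2.
$$
The normal segments of length less than $\rho$ that start in the interior of $I$ cannot cross $\sigma$, so they lie in $D$. Therefore
$$
C\rho^2\ge|D|\ge\frac\rho2\,\L(I)\ge\frac{\pi\rho}{4\kappa_0}.
$$
In every case $\rho\ge\rho_1$, for a constant $\rho_1\in(0,\rho_0]$. The collar of width $\rho_1$ then shows that $\frac12\rho_1\L(\partial M)\le|M|\le A$.
\end{proof}

\section{Smoothness of the level-set flow}

The level-set flow $X_t$ of a compact set is the largest evolution of $X$ that obeys the avoidance principle with respect to smooth solutions~\cite{Il}. We use three standard properties. It is a semigroup. It commutes with decreasing intersections. For a compact connected smooth subsurface it is obtained by evolving the boundary curves, and when one of these shrinks to a point, either a hole is filled or the whole set disappears. In particular the flow of such a subsurface stays connected.

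\begin{proof}[Proof of Theorem~\ref{continuum}]
The planar case follows from that of a large flat torus. The properties above show that the flow commutes with passing to the orientation cover, where the preimage of $X$ has at most two components. So let $\Sigma$ be closed and orientable, with $\varnothing\ne X\ne\Sigma$.

Let $U_1,U_2,\dots$ be the components of $\Sigma\setminus X$. Exhaust $U_j$ by compact connected smooth subsurfaces $Y^n_j\subset\operatorname{int}Y_j^{n+1}$, chosen so that no component of $U_j\setminus Y^n_j$ is relatively compact in $U_j$. Put $Y^n=\bigcup_{j\le n}Y^n_j$ and $X^n=\Sigma\setminus\operatorname{int}Y^n$. The $X^n$ are connected and decrease to $X$. Hence $X_t=\bigcap_nX^n_t$, and this set is connected.

Since $X^n$ is connected, $H_2(\Sigma)\to H_2(\Sigma,Y^n)$ is onto, with real coefficients. So $H_1(Y^n)\to H_1(\Sigma)$ is injective, and $H_1(Y^n)\to H_1(Y^{n+1})$ is an isomorphism for all $n$ beyond some $n_0$. For these $n$, each $Y_j^{n+1}$ with $j\le n$ is obtained from $Y^n_j$ by adding an annulus along each boundary curve, and $Y_{n+1}^{n+1}$ is a disc. Thus the boundary curves of the $X^n$ form countably many sequences $(\alpha^{i,n})_n$. For $n>k\ge n_0$ the curves $\alpha^{i,k}$ and $\alpha^{i,n}$ bound an annulus of area at most $|X^k\setminus X|$, which tends to $0$ with $k$.

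Pass to a subsequence so that the maximal time of $\alpha^{i,n}$ converges, for each $i$, to some $T_i\in[0,\infty]$. By Theorem~\ref{length} the lengths $\L(\alpha^{i,n}_t)$ are bounded as $n\to\infty$ for each $t\in(0,T_i)$. By Lemma~\ref{compact} we may assume that $\alpha^{i,n}_t$ converges smoothly on $(0,T_i)$ to an embedded solution $\Gamma^i_t$.

Fix $t>0$ different from all $T_i$. All but finitely many of the sequences bound discs $Y^n_j$, and $|U_j|\to0$. By \eqref{area} all but finitely many sequences therefore have all their members extinct before time $t$. Hence $\partial X^n_t$ converges to a finite union $\Gamma\subset X_t$ of curves $\Gamma^i_t$. By the strong maximum principle any two of these are disjoint or equal.

A point outside $\Gamma$ has a connected neighbourhood that misses $\partial X^n_t$ for large $n$. This neighbourhood is contained in $X_t$ or disjoint from it. So $X_t$ is the union of $\Gamma$ and some components of $\Sigma\setminus\Gamma$. Being connected, it is empty, a smooth curve, or a smooth subsurface. The countably many remaining times are covered by the semigroup property and (F1).
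\end{proof}

\section{Coordinates near a Jordan curve}\label{coord_sec}

By the Schoenflies theorem a two-sided Jordan curve is essential in some compact smooth annular neighbourhood. We embed this annulus isometrically in a cylinder. Thus, until the proof of Theorem~\ref{main}, we assume that
$$
\Sigma=\sphere^1\times\reals,\qquad\sphere^1=\reals/\mathbb Z,
$$
with coordinates $(x,y)$ and a metric equal to $dx^2+dy^2$ for $|y|\ge R$. The curve $\gamma$ is essential and lies in the interior of $Q=\{|y|\le R\}$. We may increase $R$ at will.

A \emph{loop} is a smooth embedded essential curve, and $\Omega(\beta)$ is the open region below $\beta$. We put $\Omega=\Omega(\gamma)$. The circles $\{y=c\}$ with $|c|\ge R$ are geodesics and act as barriers. Closing up a large band to a torus, we see that loops evolve for all time and that Lemma~\ref{compact} applies to loops in a fixed band. We write $\beta^n\to\gamma$ for uniform convergence after reparametrization.

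\begin{lem}\label{coords}
There are sequences of loops $\beta^n\to\gamma$. For any such sequence there are a homeomorphism $h$ and diffeomorphisms $h_n$ of $\Sigma$, preserving the orientation and the ends, such that:
\begin{enumerate}
\item $h$ and $h_n$ map $\{y=0\}$ onto $\gamma$ and $\beta^n$ respectively, and $h_n\to h$, $h_n^{-1}\to h^{-1}$ locally uniformly.
\item For each $\sigma>0$ we have $h_n=h$ on $\{y\le-\sigma\}$ when $n$ is large.
\item $h$ maps each circle $\{y=c\}$, $c\ne0$, onto a loop. It maps each vertical line, and the graph of each continuous function of $x$ with finitely many zeros, onto a set of area zero.
\end{enumerate}
\end{lem}

\begin{proof}
Identify $\Sigma$ with $\mathbb C\setminus\{0\}$ by $(x,y)\mapsto e^{2\pi(y+ix)}$. Let $\varphi^\pm$ be the Riemann maps from $\{\pm y>0\}$ onto the two sides of $\gamma$, normalized at $\infty$ and $0$. By Carath\'eodory's theorem they extend to homeomorphisms of the closures. The loops $\varphi^-(\{y=-1/n\})$ converge to $\gamma$.

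Given $\beta^n\to\gamma$, define $\varphi_n^\pm$ in the same way. These maps are diffeomorphisms up to the boundary by the Kellogg--Warschawski theorem. By Rad\'o's theorem, uniform convergence of Jordan curves implies uniform convergence of the normalized Riemann maps on the closed discs, so $\varphi^\pm_n\to\varphi^\pm$. For these three theorems see~\cite[Chapters 2 and 3]{Po}.

Define $\omega_n$ by $\varphi^+_n(\omega_n(x),0)=\varphi^-_n(x,0)$, and define $\omega$ likewise. Then $\omega_n\to\omega$ uniformly. Set
$$
h(x,y)=\varphi^-(x,y)\quad(y\le0),\qquad h(x,y)=\varphi^+(\omega(x),y)\quad(y\ge0),
$$
and similarly for $h_n$. Then (1) holds. Property (3) holds because $(x,y)\mapsto(\omega(x),y)$ preserves the classes of horizontal circles, vertical lines and continuous graphs.

The map $h_n$ is a diffeomorphism on each closed half. An arbitrarily $\mathcal C^0$-small change near $\{y=0\}$, which keeps the image of that circle, makes it a diffeomorphism~\cite[\S8.1]{Hi}. Finally, $h^{-1}\circ h_n$ converges smoothly to the identity on compact subsets of $\{y<0\}$. Interpolating with the identity on $\{-2\sigma_n\le y\le-\sigma_n\}$, where $\sigma_n\to0$ slowly, we obtain (2).
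\end{proof}

\begin{cor}\label{transport}
Let $\beta^n\to\gamma$. Given $\eps>0$ and a compact band, there are a loop $\beta^*$ and, for large $n$, diffeomorphisms $g_n$ with $g_n(\beta^*)=\beta^n$ that move each point of the band by less than $\eps$. The loop $\beta^*$ may be chosen generically from an open set of loops.
\end{cor}

\begin{proof}
Take $\beta^*=\beta^k$ and $g_n=h_n\circ h_k^{-1}$ for a large fixed $k$. To perturb $\beta^*$, precompose with a diffeomorphism close to the identity.
\end{proof}

\section{A straightening lemma and foliations}

The normal component $v$ of the variation field of a smooth family of solutions satisfies
\begin{equation}\label{lin}
v_t=v_{ss}+(\kappa^2+K)v.
\end{equation}
This equation preserves positivity. Since $\partial_t\,ds=-\kappa^2ds$ we have $\frac d{dt}\int v=\int Kv$. Splitting the initial data into positive and negative parts gives
\begin{equation}\label{L1}
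\|v(t)\|_1\le e^{\Lambda t}\|v(0)\|_1.
\end{equation}

Consider the foliations of $\Sigma$ by the level sets of
$$
u_1=y,\qquad u_2=y+\sin2\pi x,\qquad u_3=y+\cos2\pi x.
$$
At every point two of them are transverse. By (F1) there is $T_0>0$ such that, for $t\le T_0$, the evolved leaves form three smooth foliations with the same property on $Q$.

\begin{lem}[Straightening Lemma]\label{straight}
Given $t,\eta>0$ there is $\eps>0$ with the following property. If $|\lambda|\le R+3$ and $\ell$ is a loop in $\{|u_j-\lambda|\le\eps\}$, then throughout the time interval $[t/2,t]$ the evolution of $\ell$ is $\eta$-close in $\mathcal C^3$ to that of $\{u_j=\lambda\}$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $\ell^n$ with $\eps_n\to0$, $\lambda_n\to\lambda$ and $j$ fixed. Apply Theorem~\ref{length} with $\alpha_0=\{u_j=\lambda-\eps\}$ and $\eps$ arbitrarily small. It shows that the lengths of the evolutions of the $\ell^n$ are bounded at every positive time. By Lemma~\ref{compact} a subsequence converges smoothly. The limit lies between the evolutions of $\{u_j=\lambda\pm\eps\}$ for every $\eps>0$, so it is the evolution of $\{u_j=\lambda\}$. This is a contradiction.
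\end{proof}

The next proof follows the plan of~\cite{L1}.

\begin{thm}\label{bound}
If $\beta^n\to\gamma$ then $\sup_n\L(\beta^n_t)<\infty$ for every $t>0$.
\end{thm}

\begin{proof}
Length decreases, so we may assume $t\le T_0$. Fix $\eta$ small compared with the angles of transversality on $Q$ at time $t$. Choose $\beta^*$ and $g_n$ by Corollary~\ref{transport}, so that Lemma~\ref{straight} applies to all the loops
$$
\ell^{\lambda}=g_n(\{u_j=\lambda\}),\qquad|\lambda|\le R+3,\quad j=1,2,3.
$$
We may assume that each $u_j$ is a Morse function on $\beta^*$. Then there is $N$, independent of $n$, such that every $\ell^\lambda$ meets $\beta^n$ in at most $N$ points. By (F2) the same holds at time $t$.

Fix $j$. Let $v^\lambda>0$ be the normal variation of the evolving family $\ell^\lambda$, and let $A(\lambda)$ be the area between $\ell^{-R-3}$ and $\ell^\lambda$ at time $0$. Then $A'(\lambda)=\|v^\lambda(0)\|_1$. On $[t/2,t]$ the geometry of the leaves is uniformly controlled. So \eqref{L1} and the interior $L^1$--$L^\infty$ estimate for \eqref{lin} give
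$$
\sup v^\lambda(t)\le CA'(\lambda).
$$
The loops $\ell^\lambda_t$ foliate a region containing $Q$. Let $F_j$ be the function that equals $A(\lambda)$ on $\ell^\lambda_t$. Then $|\nabla F_j|=A'(\lambda)/v^\lambda(t)\ge1/C$. At each point of $Q$ two of the three gradients are uniformly transverse, by the choice of $\eta$. Since $\beta^n_t\subset Q$ for large $n$, the area formula gives
$$
\L(\beta^n_t)\le C\sum_j\int_{\beta^n_t}|\partial_sF_j|\,ds=C\sum_j\int\#(\beta^n_t\cap\ell^\lambda_t)\,dA(\lambda)\le C'N.\qedhere
$$
\end{proof}

\section{Cancellation in the linearized flow}

The constant in the next lemma depends only on $\Sigma$. No bound on the length or curvature of the curve is needed.

\begin{lem}\label{cancel}
Let $v$ solve \eqref{lin} along the evolution of a loop. Suppose that $v(0)$ is supported in an arc $I$ whose diameter in $\Sigma$ is at most $\eps$, that it changes sign once along $I$, and that $\int v(0)\,ds=0$. Then for $0<\tau\le\min(t,1)$,
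$$
\|v(t)\|_1\le Ce^{\Lambda t}\left(\eps^{1/2}\tau^{-1/4}+\tau\right)\|v(0)\|_1.
$$
\end{lem}

\begin{proof}
By \eqref{L1} we may assume that $t=\tau$, $\eps\le r_0/2$ and $\|v(0)\|_1=1$. After changing sign if necessary, $v(0)$ has a primitive $w_0$ supported in $I$ with $0\le w_0\le1$. Solve $\Box w=0$ with initial value $w_0$.

The function $\bar v=w_s$ satisfies $\bar v_t=\bar v_{ss}+\kappa^2\bar v$, and this equation does not increase $L^1$ norms. By Duhamel's formula and \eqref{L1},
$$
\|v(\tau)-\bar v(\tau)\|_1\le C\tau.
$$
The number of sign changes of $\bar v$ does not increase~\cite{An88}, so it is at most two. Since $w\ge0$ it follows that $\|\bar v(\tau)\|_1\le2\max w(\tau)$.

To bound $w$, let $r$ be the distance from a point of $I$, let $\theta=t+\eps^2$, and set
$$
H=2\eps^{1/2}\theta^{-1/4}e^{-r^2/4\theta}.
$$
On $\{r\le r_0\}$, for every unit vector $e$,
$$
\frac{\nabla^2H(e,e)}{H}=-\frac{\nabla^2r^2(e,e)}{4\theta}+\frac{(\partial_er^2)^2}{16\theta^2}\le-\frac1{4\theta}+\frac{r^2}{4\theta^2}=\frac{H_t}H.
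$$
So $\Box H\ge0$ there, by \eqref{box}. Let $\xi(r)$ be a cutoff that equals $1$ for $r\le r_0/2$ and $0$ for $r\ge r_0$. Where $\xi'\ne0$ and $t\le1$, both $H$ and $|\nabla H|$ are at most $C\eps^{1/2}$. Hence $\Box(\xi H)\ge-C\eps^{1/2}$. At $t=0$ we have $\xi H\ge1$ on $I$. The maximum principle gives
$$
w(\tau)\le\xi H+C\eps^{1/2}\tau\le C\eps^{1/2}\tau^{-1/4}.\qedhere
$$
\end{proof}

\section{Stability}

\begin{thm}\label{stable}
Let $\beta^n\to\gamma$ and suppose that $\one_{\Omega(\beta^n)}$ converges weakly-$*$. Then for every $t>0$
$$
|\Omega(\beta^n_t)\,\triangle\,\Omega(\beta^m_t)|\to0\qquad\text{as }n,m\to\infty.
$$
\end{thm}

\begin{proof}
If a piecewise smooth path of loops joins $\beta^n$ to $\beta^m$, and $v^\lambda$ is the normal variation of their evolutions, then
\begin{equation}\label{swept}
|\Omega(\beta^n_t)\,\triangle\,\Omega(\beta^m_t)|\le\int\|v^\lambda(t)\|_1\,d\lambda.
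\end{equation}
We construct a path for which the right side is small.

Let $h,h_n$ be as in Lemma~\ref{coords}. Fix a small $\sigma>0$, and let $n,m$ be large depending on $\sigma$. We write $o(1)$ for a quantity that is bounded, for all such $n,m$, by a function of $\sigma$ that tends to $0$ with $\sigma$. For $u:[0,1]\to[0,1]$ let $\Gamma_n(u)$ be the curve
$$
x\mapsto h_n\big(x,\ \sigma u(x)-\sigma\big).
$$
Thus $\Gamma_n(1)=\beta^n$, and $\Gamma_n(0)=\Gamma_m(0)$ is a fixed loop $\alpha$.

\emph{Step 1: matching areas.} Put
$$
F_n(x)=|h_n([0,x]\times[-\sigma,0])|=|\Omega(\beta^n)\cap h_n([0,x]\times[-\sigma,1])|.
$$
By parts (1) and (3) of Lemma~\ref{coords}, the indicator function of $h_n([0,x]\times[-\sigma,1])$ converges in $L^1$ to that of $h([0,x]\times[-\sigma,1])$. The latter depends continuously on $x$ in $L^1$. By the hypothesis, the monotone functions $F_n$ converge pointwise to a continuous limit, and hence uniformly. So $\sup|F_n-F_m|=o(1)$. Also, each set $h_n([x,x+2\sigma]\times[-\sigma,0])$ has diameter $o(1)$, and therefore area $o(1)$.

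\emph{Step 2: hybrid curves.} Let $\xi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $\xi'>0$ in between. Define
$$
\zeta(x)=\xi\Big(\frac{x-\sigma}\sigma\Big)\xi\Big(\frac{1-\sigma-x}\sigma\Big),\qquad
u^-_p=\zeta\,\xi\Big(\frac{x-p}\sigma\Big),\qquad u^+_q=\zeta\,\xi\Big(\frac{q-x}\sigma\Big).
$$
For $p\ge q+\sigma$ let $\beta(p,q)$ be the closed curve that follows $\Gamma_m(u^+_q)$ for $x\le q$ and $\Gamma_n(u^-_p)$ for $x\ge q$. It is smooth because $h_n=h_m$ near $\{y=-\sigma\}$.

The parts of these two pieces that lie strictly above $\alpha$ have parameters $x$ at distance at least $\sigma$ from each other in $\sphere^1$. Since $h$ is injective and $h_n,h_m\to h$, they are disjoint for large $n,m$. So $\beta(p,q)$ is a loop. The same is true if $u^+_q$ or $u^-_p$ is multiplied by a constant in $[0,1]$.

Let $G^-(p)$ be the area between $\Gamma_n(u^-_p)$ and $\Gamma_n(\zeta)$. Let $G^+(q)$ be the area between $\alpha$ and $\Gamma_m(u^+_q)$. These functions are smooth and nondecreasing, and each has positive derivative wherever it lies strictly between its extreme values. On $[0,1]$ they are within $o(1)$ of $F_n$ and $F_m$ respectively. By Step 1 there is a positive $\eta=o(1)$ such that
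\begin{equation}\label{match}
|G^-(x')-G^+(x)|<\eta\qquad\text{for }x\in[0,1],\ x\le x'\le x+\sigma.
\end{equation}

\emph{Step 3: the path.} If $G^+(1)\le4\eta$, we move monotonically from $\beta^n$ to $\alpha$ and then to $\beta^m$. This sweeps out area $o(1)$.

Otherwise, for $\lambda\in J=[\eta,G^+(1)-3\eta]$ define $p=p(\lambda)$ and $q=q(\lambda)$ by
$$
G^+(q)=\lambda,\qquad G^-(p)=\lambda+\eta.
$$
By \eqref{match} these are well defined and smooth, and $p>q+\sigma$. The loops $\beta(p(\lambda),q(\lambda))$ form the main part of the path. We reach the first of them from $\beta^n$ by lowering the profile $1$ linearly to $u^-_p$ and then raising the other profile from $0$ to $u^+_q$. We reach $\beta^m$ from the last of them by lowering $u^-_p$ to $0$ and then raising $u^+_q$ to $1$. These four moves are monotone, and each sweeps out area at most $3\eta+o(1)$. By \eqref{L1} the monotone moves contribute at most $e^{\Lambda t}o(1)$ to \eqref{swept}, in either case.

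\emph{Step 4: the main part.} For $\lambda\in J$ the function $v^\lambda(0)$ is nonnegative with integral $1$ over $x\in[q-\sigma,q]$. It is nonpositive with integral $-1$ over $x\in[p,p+\sigma]$, and it vanishes elsewhere.

If $q(\lambda)<x<p(\lambda)$ then $G^-(x)-\eta\le\lambda\le G^+(x)$. By Fubini's theorem and \eqref{match},
$$
\int_J\big(p(\lambda)-q(\lambda)\big)\,d\lambda\le2\eta.
$$
So $p-q\le\sqrt\eta$ outside a set of $\lambda$ of measure at most $2\sqrt\eta$. On the exceptional set we use \eqref{L1}. For all other $\lambda$, the arc over $[q-\sigma,p+\sigma]$ has diameter $o(1)$, and we use Lemma~\ref{cancel}. The length of $J$ is at most $|Q|$. Hence, for any $0<\tau\le\min(t,1)$,
$$
|\Omega(\beta^n_t)\,\triangle\,\Omega(\beta^m_t)|\le Ce^{\Lambda t}\left(o(1)\,\tau^{-1/4}+\tau\right).
$$
Let $n,m\to\infty$, then $\sigma\to0$, and finally $\tau\to0$.
\end{proof}

\section{Convergence}

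We now show that neither the limiting curve nor the limiting density changes in a short time.

\begin{thm}\label{initial}
Let $\beta^n\to\gamma$ and $0\le t_n\to0$. Then
$$
\beta^n_{t_n}\to\gamma\qquad\text{and}\qquad\one_{\Omega(\beta^n_{t_n})}-\one_{\Omega(\beta^n)}\rightharpoonup0.
$$
\end{thm}

\begin{proof}
Let $h,h_n$ be as in Lemma~\ref{coords}, and fix $\eps>0$. The loops $h(\{y=\pm\eps/2\})$ are barriers, so $\beta^n_{t_n}\subset h(\{|y|<\eps\})$ for large $n$.

Choose a smooth map $W:\Sigma\to\sphere^1$ that is within $\eps$ of $x\circ h^{-1}$ on $Q$. Let $w$ be the circle-valued solution of $\Box w=0$ on $\beta^n_t$ with initial value $x\circ h_n^{-1}$. By the maximum principle $w_s$ never vanishes, so $w(\cdot,t)$ is a diffeomorphism from $\beta^n_t$ to $\sphere^1$. For large $n$ the difference $w-W$ has a real lift that is initially bounded by $2\eps$. By \eqref{box} it is bounded by $2\eps+C_Wt$ at time $t$. So for large $n$, every $p\in\beta^n_{t_n}$ has $h^{-1}(p)$ within $5\eps$ of $(w(p,t_n),0)$. Parametrizing by $w$ proves the first claim.

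For the second claim, let $c$ be the graph of a smooth function of $x$, and let $Q'\supset Q$ be a band containing $c$ well inside it. Take $\beta^*$ and $g_n$ from Corollary~\ref{transport}, with $\beta^*$ transverse to $c$, and put $\ell^n=g_n(c)$. By (F2), $\ell^n_t$ meets $\beta^n_t$ in at most $N=\#(c\cap\beta^*)$ points.

Consider the region $Q'\cap\Omega(\beta^n_t)\cap\Omega(\ell^n_t)$. Except at finitely many times it has at most $N$ corners, and its Euler characteristic is at most $N+1$ in absolute value. By Gauss--Bonnet the derivative of its area is bounded independently of $n$. So its area changes by $O(t_n)$ on $[0,t_n]$. Using vertical translates of $c$ as barriers, we also have $|\Omega(\ell^n_t)\triangle\Omega(c)|\le C_c\,\eps$ for $t\le t_n$ and $n$ large. Since $\eps$ is arbitrary,
$$
\int_{\Omega(c)}\left(\one_{\Omega(\beta^n_{t_n})}-\one_{\Omega(\beta^n)}\right)\to0.
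$$
The indicator functions of regions between two smooth graphs span a dense subspace of $L^1$, so the claim follows.
\end{proof}

\section{Existence and uniqueness}\label{proof_sec}

For measurable $f:\gamma\to[0,1]$ we write $\beta^n\to(\gamma,f)$ if $\beta^n\to\gamma$ and $\one_{\Omega(\beta^n)}\rightharpoonup\one_\Omega+f$.

\begin{lem}\label{approx}
For every $f$ there are loops $\beta^n\to(\gamma,f)$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{coords} to any sequence of loops converging to $\gamma$. Given $n$, choose $k$ so large that $h_k$ is within $1/n$ of $h$ on $\{|y|\le1\}$ and $\gamma\subset h_k(\{|y|<1/n\})$. The function $\Theta=\one_\Omega+f$ equals $1$ below this band and $0$ above it. Divide the band into the cells
$$
h_k\left([i/n,(i+1)/n]\times[-1/n,1/n]\right).
$$
In each cell choose a height $y$ such that the area of the part of the cell below that height equals the integral of $\Theta$ over the cell. Smooth the resulting step function, changing the region under it by area less than $1/n$. Let $\beta^n$ be the image of its graph under $h_k$. Then $\beta^n\to\gamma$, and the weak-$*$ convergence holds because the diameters of the cells tend to $0$.
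\end{proof}

\begin{thm}\label{cylinder}
In the cylinder, every embedded solution emanating from $\gamma$ has a density, and each $f$ is the density of exactly one such solution on $(0,\infty)$. This solution depends continuously on $(\gamma,f)$ in the sense of Theorem~\ref{main}(4).
\end{thm}

\begin{proof}
Let $\beta^n\to(\gamma,f)$. By Theorem~\ref{bound} and Lemma~\ref{compact}, every subsequence of the flows $\beta^n_t$ has a further subsequence that converges smoothly on compact subintervals of $(0,\infty)$. By Theorem~\ref{stable} all the limits agree. Interlacing two sequences shows that the limit $\gamma^f_t$ depends only on $(\gamma,f)$.

Given $t_k\to0^+$, choose $n_k\to\infty$ so that $\beta^{n_k}_{t_k}$ is within $1/k$ of $\gamma^f_{t_k}$, both uniformly and in the area of the symmetric difference. Theorem~\ref{initial} shows that $\gamma^f_{t_k}\to(\gamma,f)$. So $\gamma^f_t$ emanates from $\gamma$ and has density $f$.

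Conversely, let $\gamma_t$ be an embedded solution emanating from $\gamma$. Suppose that $\one_{\Omega_t}$ converges weakly-$*$ along each of two sequences $\tau_n,\tau'_n\to0$. After passing to subsequences we have $\tau_n<\tau_n'$. Theorem~\ref{initial}, with $\beta^n=\gamma_{\tau_n}$ and $t_n=\tau'_n-\tau_n$, shows that the two limits agree. So $\one_{\Omega_t}$ converges as $t\to0^+$. The limit takes values in $[0,1]$, and it equals $1$ below $\gamma$ and $0$ above $\gamma$. Hence the solution has a density $f$. Now $\gamma_{1/n}\to(\gamma,f)$, and therefore
$$
\gamma_t=\lim_n\gamma_{t+1/n}=\gamma^f_t.
$$

Finally, let $(\gamma^n,f^n)$ converge to $(\gamma,f)$, and let $\gamma^n_t$ be the corresponding solutions. The weak-$*$ topology is metrizable on bounded sets, so there are $\tau_n\to0^+$ with $\gamma^n_{\tau_n}\to(\gamma,f)$. By the first paragraph $\gamma^n_{t+\tau_n}$ converges to $\gamma^f_t$ on compact subintervals, and hence so does $\gamma^n_t$.
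\end{proof}

It remains to rule out self-intersections. The argument uses the idea behind the monotonicity of the $r$-multiplicity in~\cite{L1,L2}.

\begin{lem}\label{embedded}
In the cylinder, every smooth immersed solution $\gamma_t$ emanating from $\gamma$ is embedded.
\end{lem}

\begin{proof}
Take $h$ from Lemma~\ref{coords}, and parametrize so that $\gamma_t\to h(\cdot,0)$ uniformly. For $x_0\in\{0,\frac14\}$ let $S(x)=\sin2\pi(x-x_0)$, and consider the Jordan curves
$$
c^\lambda=h(\{y+S(x)=\lambda\}),\qquad|\lambda|\le1.
$$
They are essential, pairwise disjoint and of area zero. By Theorem~\ref{cylinder} they have unique embedded evolutions $c^\lambda_t$. These are pairwise disjoint and continuous in $\lambda$, so they fill the region between $c^{-1}_t$ and $c^1_t$. The point $h(x,0)$ lies above or below $c^\lambda$ according as $S(x)>\lambda$ or $S(x)<\lambda$.

It is enough to prove embeddedness for small $t$. Suppose that $\gamma_t(x)=\gamma_t(x')$ with $x\ne x'$. Since $\gamma$ is injective, the shorter arc $I$ between $x$ and $x'$ is small and its image lies in a small ball. For one of the two choices of $x_0$ we have $|S|\le\frac34$ on $I$. As $t$ is small, $\gamma_t(x)\in c^\lambda_t$ for some $|\lambda|\le\frac45$. Also $\gamma_t(x_0+\frac14)$ lies above $c_t^{9/10}$, and $\gamma_t(x_0-\frac14)$ lies below $c_t^{-9/10}$.

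The immersed arc $\gamma_t(I)$ returns to its starting point. It is not contained in $c^\lambda_t$, since it would then cover that essential curve. So for some $z\in I$ the point $\gamma_t(z)$ lies strictly above $c^\lambda_t$, say; the other case is symmetric. Choose $\lambda<\lambda_1<\lambda_2<\frac9{10}$ so that $\gamma_t(z)$ lies above $c^{\lambda_2}_t$. The four parameters $x,z,x',x_0+\frac14$ are in cyclic order, and their images lie alternately below $c_t^{\lambda_1}$ and above $c_t^{\lambda_2}$.

We claim that four such parameters exist at every time $\tau\in(0,t)$. Let $G^+$ be the subset of $\sphere^1\times[\tau,t]$ on which the solution lies strictly above the evolution of $c^{\lambda_2}$. Let $G^-$ be the subset on which it lies strictly below the evolution of $c^{\lambda_1}$. These are disjoint open sets.

Every component of $G^\pm$ reaches time $\tau$. Indeed, suppose that one does not, and let $\rho>0$ be the distance to the relevant evolving curve. Just after the component appears, $\rho$ is small on it and vanishes on its parabolic boundary. By \eqref{box}, $\Box\rho\le C\rho$ at the spatial critical points of $\rho$. This contradicts the maximum principle.

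So the four points are joined to time $\tau$ by paths lying alternately in $G^-$ and $G^+$. By the Jordan curve theorem the endpoints of these paths alternate as well, which proves the claim. Letting $\tau\to0$, we obtain four points in cyclic order at which alternately $S\le\lambda_1$ and $S\ge\lambda_2$. This is impossible for a sine function.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $\gamma$ is two-sided. An annular neighbourhood of $\gamma$ is isometric to part of a cylinder as in Section~\ref{coord_sec}. Smooth curves on either side of $\gamma$ act as barriers, so solutions emanating from $\gamma$, or from nearby curves, stay in this neighbourhood for a uniform time. By (F1) a maximal solution is determined by its restriction to small times, and smooth convergence at one positive time persists. Thus existence and (1), (3) and (4) follow from Theorem~\ref{cylinder} and Lemma~\ref{embedded}. Part (2) holds because there is only one density exactly when $|\gamma|=0$.

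If $\gamma$ is one-sided, its preimage in the orientation cover is a single two-sided Jordan curve $\tilde\gamma$. The deck involution $\iota$ acts on $\tilde\gamma$ as a half-turn and exchanges its sides. A solution emanating from $\gamma$ lifts to an $\iota$-equivariant solution emanating from $\tilde\gamma$. The lift is embedded, and hence so is the original solution.

Conversely, let $\tilde\gamma_t$ be an $\iota$-invariant solution emanating from $\tilde\gamma$. Then $\iota$ induces an involution of its parameter circle, which converges uniformly to the half-turn as $t\to0^+$. So the quotient $\tilde\gamma_t/\iota$ emanates from $\gamma$.

Now $\iota$ takes the solution with density $f$ to the solution with density $1-f\circ\iota$. Hence the maximal solutions emanating from $\gamma$ are in bijection with the densities on $\tilde\gamma$ that satisfy
$$
f+f\circ\iota=1.
$$
The constant $\frac12$ is one such density. The indicator function of a half-open arc from a point $p$ to $\iota(p)$ is another, and the two differ if $|\gamma|>0$. This proves existence and (2).
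\end{proof}

\begin{proof}[Proof of Corollary~\ref{spherecor}]
Let $\Omega_t$ be the disc bounded by $\gamma_t$ on the side of $\Omega$. Then $|\Omega_t|\to A_f$ as $t\to0^+$, and \eqref{area} gives
$$
|\Omega_t|-2\pi=e^t(A_f-2\pi).
$$
By (F1) the solution exists until $|\Omega_t|$ reaches $0$ or $4\pi$, which gives the formula for $T$. As $f$ varies, $A_f$ takes exactly the values in $[\,|\Omega|,\ |\Omega|+|\gamma|\,]$, which gives the last statement.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} B. Andrews and P. Bryan, \emph{A comparison theorem for the isoperimetric profile under curve-shortening flow}, Comm. Anal. Geom. 19 (2011), 503--539.

\bibitem{An88} S. Angenent, \emph{The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. 390 (1988), 79--96.

\bibitem{An90} S. Angenent, \emph{Parabolic equations for curves on surfaces. Part I. Curves with $p$-integrable curvature}, Ann. of Math. 132 (1990), 451--483.

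\bibitem{An91} S. Angenent, \emph{Parabolic equations for curves on surfaces. Part II. Intersections, blow-up and generalized solutions}, Ann. of Math. 133 (1991), 171--215.

\bibitem{BR} V. Bayle and C. Rosales, \emph{Some isoperimetric comparison theorems for convex bodies in Riemannian manifolds}, Indiana Univ. Math. J. 54 (2005), 1371--1394.

\bibitem{EH} K. Ecker and G. Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. 105 (1991), 547--569.

\bibitem{GH} M. Gage and R. Hamilton, \emph{The heat equation shrinking convex plane curves}, J. Differential Geom. 23 (1986), 69--96.

\bibitem{Gr} M. Grayson, \emph{Shortening embedded curves}, Ann. of Math. 129 (1989), 71--111.

\bibitem{Gru} M. Gr\"uter, \emph{Boundary regularity for solutions of a partitioning problem}, Arch. Rational Mech. Anal. 97 (1987), 261--270.

\bibitem{Ha} R. Hamilton, \emph{Isoperimetric estimates for the curve shrinking flow in the plane}, in Modern Methods in Complex Analysis, Ann. of Math. Stud. 137 (1995), 201--222.

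\bibitem{He} O. Hershkovits, \emph{Mean curvature flow of Reifenberg sets}, Geom. Topol. 21 (2017), 441--484.

\bibitem{Hi} M. Hirsch, \emph{Differential Topology}, Springer, 1976.

\bibitem{Il} T. Ilmanen, \emph{The level-set flow on a manifold}, Proc. Sympos. Pure Math. 54, Part 1 (1993), 193--204.

\bibitem{LL} C. Lam and J. Lauer, \emph{The level-set flow of the topologist's sine curve is smooth}, arXiv:1601.02442.

\bibitem{L1} J. Lauer, \emph{A new length estimate for curve shortening flow and low regularity initial data}, Geom. Funct. Anal. 23 (2013), 1934--1961.

\bibitem{L2} J. Lauer, \emph{The evolution of Jordan curves on $\sphere^2$ by curve shortening flow}, arXiv:1601.05704.

\bibitem{Ma} S. Ma, \emph{The continuity of curvature flow in Fr\'echet distance}, arXiv:2312.15005.

\bibitem{Mo} F. Morgan, \emph{Regularity of isoperimetric hypersurfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. 355 (2003), 5041--5052.

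\bibitem{Po} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.

\bibitem{ST1} A. Sobnack and P. M. Topping, \emph{Delayed parabolic regularity for curve shortening flow}, arXiv:2408.04049.

\bibitem{ST2} A. Sobnack and P. M. Topping, \emph{The Harnack inequality without convexity for curve shortening flow}, arXiv:2601.13767.

\bibitem{ZOKA} Y. Zhang, C. Olson, I. Khan and S. Angenent, \emph{Nonconvex ancient solutions to curve shortening flow}, arXiv:2204.05253.

\end{thebibliography}

\end{document}
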